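\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Hamiltonian Gadgets of Polylogarithmic Strength\\ using Projected Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every $k$-local Hamiltonian on a lattice of $n$ qubits can be simulated, with error $\varepsilon$ in operator norm, by a time-independent $2$-local qubit Hamiltonian whose total interaction strength at each qubit is polylogarithmic in $n/\varepsilon$. Earlier perturbative gadgets need polynomial strength for this task. The simulation reproduces the low-lying spectrum, the thermal states and the dynamics, and it assumes neither a spectral gap nor decay of correlations. On arbitrary interaction graphs of bounded degree we obtain strength $e^{O(\sqrt{\log(n/\varepsilon)})}$. Our construction is a polynomial of degree $p$ in a coupling constant $t$, with $2$-local coefficients, whose projection onto a dressed subspace matches the target with error $O(t^{2p+1})$. Along the way, we build a $2$-local device that generates exponentially many Pauli strings through a few couplings to each qubit.
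\end{abstract}

\section{Introduction}

Replacing a Hamiltonian that has many-body interactions by one that has only two-body interactions is a basic step in Hamiltonian complexity~\cite{KKR,OT,BH}, in adiabatic computation~\cite{KKR,JF}, and in the theory of analogue quantum simulation~\cite{CMP,ZA}. The standard tool is the \emph{perturbative gadget}: ancillary qubits with a large excitation energy are coupled to the system, and their virtual excitations generate the desired terms. The price is well known. To simulate $n$ qubits with error $\varepsilon$, the interactions must be stronger than those of the target by a factor polynomial in $n/\varepsilon$. Equivalently, on hardware with bounded couplings, every simulated energy gap shrinks by that factor. Harley et al.~\cite{Harley24} identify this growth as a main obstacle to scalable analogue simulation.

In this paper, we show that the polynomial factor is unnecessary. We construct $2$-local qubit simulators in which the sum of all couplings at any one qubit is:
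\begin{enumerate}
\item $(\log(n/\varepsilon))^{O(1)}$, if the target is a finite-range Hamiltonian on a lattice of any fixed dimension.
\item $e^{O(\sqrt{\log(n/\varepsilon)})}$, if the target lives on any graph of bounded degree.
\end{enumerate}
In both cases $O(n(n/\varepsilon)^\delta)$ ancillas suffice, for any fixed $\delta>0$; see Corollary~\ref{cor:main}. The target may be gapless or critical.

The method resembles the projected polynomials of Gawlik and Leok~\cite{GL}. They observed that if a matrix polynomial is going to be projected, then its coefficients should be chosen for the accuracy of the projection alone. The part of the error that the projection removes can be ignored, and a parity argument disposes of half of the remaining order conditions. In this way the polar factor of a polynomial of degree $p$ approximates a unitary exponential with error $O(t^{2p+1})$. We work with a polynomial $\cH(t)$ whose coefficients are $2$-local Hamiltonians. The projection is now the compression to a nearly invariant subspace. Errors that point out of this subspace are removed by moving the subspace in the Grassmannian. Errors of odd order inside it vanish by parity. The $p$ conditions that survive are met by the $p$ coefficients of $\cH(t)$; see Theorem~\ref{thm:poly}.

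The main difficulty is that the $m$th condition involves exponentially many Pauli strings, of weight up to a multiple of $m$. One gadget per string would attach exponentially many couplings to each qubit, and each new gadget would create errors of low order. We avoid both problems with a device that we call a \emph{cell}. A cell stores a table of strings and reaches each system qubit through a bounded number of couplings, all of which vanish on its vacuum.

The construction has limitations. The exponent of the logarithm is large, and we have not optimized it. The interaction graph of the simulator is not a lattice, and one ancilla in each cell has many weak couplings. The encoding is quasi-local, but it changes each single-qubit observable by an inverse polylogarithmic amount. Some distortion of this kind is to be expected, since a locality-reducing gadget whose encoding is within $\eta$ of the identity needs strength of order at least $1/\eta$~\cite{Harley24}.

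There have been several earlier approaches to the strength of gadgets. Bravyi, DiVincenzo, Loss and Terhal~\cite{BDLT} use bounded strength, but obtain the ground energy only up to an error proportional to $n$, which does not resolve spectral gaps. Cao and Nagaj~\cite{CN} make each coupling weak at the cost of polynomially many couplings per qubit. Bausch~\cite{Bausch} concentrates the large scale in a single strong interaction. Aharonov and Zhou~\cite{AZ} prove that the related task of degree reduction is in general impossible at constant strength. The closest result is that of Harley and Christandl~\cite{HC}, who reach polylogarithmic strength by extrapolating expectation values classically within a phase of matter. Our simulator is a single Hamiltonian, and it needs neither extrapolation nor any hypothesis on the phase. To our knowledge it is the first with subpolynomial strength and total error $\varepsilon$ for general targets.

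Several ingredients are adapted from elsewhere. We move the subspace by a local Schrieffer--Wolff transformation~\cite{DFFR,BDL}, truncated at high order as in the theory of prethermalization~\cite{ADHH}. Cancelling errors by counterterms goes back at least to Symanzik~\cite{Symanzik}. A cell combines Feynman's clock and its switches~\cite{Feynman,Nagaj} with the routing tree of the bucket-brigade memory~\cite{GLM}.

\paragraph{Organization}
Section~\ref{sec:results} states the results. The main ones are Theorem~\ref{thm:poly}, on projected polynomials, and Theorem~\ref{thm:sim} and Corollary~\ref{cor:main}, on simulation. Section~\ref{sec:proofs} contains the proofs. Section~\ref{sec:computing} explains how the couplings are computed.

\section{Statement of Results}\label{sec:results}

A \emph{Pauli string} is a tensor product of the matrices $I,X,Y,Z$, and its \emph{weight} is the number of factors other than $I$. For an operator $F=\sum_P f_PP$ we write
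\[
|F|_1=\sum_P|f_P|,\qquad \str(F)=\max_v\sum_{P\text{ acts on }v}|f_P|,
\]
and we call $\str(F)$ the \emph{strength} of $F$. We say that $F$ is \emph{$k$-local} if all its strings have weight at most $k$. The operator norm is denoted by $\|\cdot\|$.

Throughout, the target $H$ is a traceless $k$-local Hamiltonian on $n$ \emph{system} qubits with $\str(H)\le1$. Its \emph{interaction graph} joins two qubits if some string of $H$ acts on both. Let $\cB(v,m)$ be the ball of radius $m$ about $v$ in this graph. Given an integer $p\ge1$, put
\[
b=\max\bigl\{2,\ \max_v|\cB(v,p)|\bigr\}.
\]
Ancillas are qubits. We write $N$ for the operator that counts the ancillas in state $\ket1$, and $\iota$ for the isometry $\psi\mapsto\psi\otimes\ket{0\cdots0}$. The letter $C$ denotes constants that depend only on $k$.

\subsection{Projected Polynomials of Hamiltonians}

To motivate the first theorem, consider a gadget of the usual form $\cH_0+t\cH_1$, where $\cH_0$ penalizes excited ancillas. Its effective Hamiltonian is a multiple of $t^2H$, plus a scalar, plus terms of higher order in $t$. The latter are summed over the whole system, so they are negligible only if $t$ is polynomially small in $n$. It is natural to ask how much is gained by a polynomial of higher degree. The answer is two orders per coefficient, with constants that grow slowly with the degree.

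\begin{theorem}\label{thm:poly}
Let $p\ge1$. There are numbers $2\le K\le(bp)^C$ and $g\in[1/K,1]$, a real polynomial $\theta$, and a polynomial
\[
\cH(t)=\cH_0+t\cH_1+\dots+t^p\cH_p
\]
whose coefficients are $2$-local Hamiltonians on the system and at most $n(bp)^{Cp}$ ancillas, with the following property. For $0<t\le1/K$ we have $\str(\cH(t))\le K$, and there is a unitary $U$ such that
\begin{equation}\label{eq:poly}
U^*\cH(t)U=\theta(t)I+gt^2H\otimes I+A+E,
\end{equation}
where $A$ and $E$ are Hermitian and
\[
A\iota=0,\qquad A\ge\tfrac12N,\qquad \|E\|\le nK(Kt)^{2p+1}.
\]
Moreover, $\|U^*OU-O\|\le wKt\|O\|$ for every operator $O$ on $w$ system qubits.
\end{theorem}

In particular, the compression of $\cH(t)$ to the range of $U\iota$ is $\theta(t)I+gt^2H+O(t^{2p+1})$. The unitary is quasi-local. The proof places each ancilla at a system qubit and gives $U=e^S$, where $S$ is a sum of skew-Hermitian terms, each supported in a ball of radius $2p^2$.

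\subsection{Simulation by Two-Local Hamiltonians}

Let $0<\varepsilon<1$ and $\Delta\ge1$. We say that $H'$ \emph{$(\varepsilon,\Delta)$-simulates} $H$ if there is a unitary $U$ such that
\begin{equation}\label{eq:sim}
U^*H'U=H\otimes I+A+E,\qquad A\iota=0,\qquad A\ge\Delta N,\qquad\|E\|\le\varepsilon,
\end{equation}
with $A$ and $E$ Hermitian, and such that $\|U^*OU-O\|\le w\Delta^{-1/2}\|O\|$ for every $O$ on $w$ system qubits. Note that $H$ appears in~\eqref{eq:sim} without rescaling, and that $\varepsilon$ bounds the total error, not the error per qubit.

\begin{theorem}\label{thm:sim}
For all $p\ge1$, $\varepsilon$ and $\Delta$, there is a $2$-local Hamiltonian $H'$ that $(\varepsilon,\Delta)$-simulates $H$, uses at most $n(bp)^{Cp}$ ancillas, and satisfies
\[
\str(H')\le(bp)^C\max\bigl\{\Delta,\ (n/\varepsilon)^{2/p}\bigr\}.
\]
Its coefficients can be computed with $n(bp)^{Cp}$ operations on real numbers.
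\end{theorem}

Optimizing over $p$ gives the bounds announced in the introduction.

\begin{corollary}\label{cor:main}
Fix $k$ and $\delta>0$, and let $L=\log(n/\varepsilon)\ge3$. In each of the following cases, $H$ is $(\varepsilon,\Delta)$-simulated by a $2$-local Hamiltonian $H'$ with $O(n(n/\varepsilon)^\delta)$ ancillas.
\begin{enumerate}
\item[(i)] If $|\cB(v,m)|\le(cm)^D$ for fixed $c,D$ and all $v$ and $m\ge1$, then $\str(H')\le\Delta L^{O(1)}$. This includes all finite-range Hamiltonians on $\mathbb Z^D$.
\item[(ii)] If the interaction graph has bounded degree, then $\str(H')\le\Delta e^{O(\sqrt L)}$.
\end{enumerate}
\end{corollary}

\subsection{Spectra, Dynamics and Thermal States}

Our last statement records what~\eqref{eq:sim} implies. Write $E_1\le E_2\le\cdots$ for eigenvalues, $\rho_\beta(H)=e^{-\beta H}/\tr e^{-\beta H}$ for the thermal state, and $\mathcal P(F)=F(F^*F)^{-1/2}$ for the polar factor of a matrix of full column rank.

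\begin{corollary}\label{cor:physics}
Suppose that $H'$ $(\varepsilon,\Delta)$-simulates $H$ using $n_a$ ancillas, and let $\mathcal U=U\iota$.
\begin{enumerate}
\item[(i)] If $E_j(H)\le E_1(H)+\Delta$, then $|E_j(H')-E_j(H)|\le\varepsilon$.
\item[(ii)] Let the $r$ columns of $\Phi$ be an orthonormal basis of the ground space of $H$, and let the gap above it be at least $\gamma$, where $4\varepsilon\le\gamma\le\Delta$. Let $\Pi'$ project onto the $r$ lowest eigenvectors of $H'$. Then $\|\mathcal P(\Pi'\mathcal U\Phi)-\mathcal U\Phi\|\le4\varepsilon/\gamma$.
\item[(iii)] For all real $\tau$, $\|e^{-i\tau H'}\mathcal U-\mathcal Ue^{-i\tau H}\|\le\varepsilon|\tau|$.
\item[(iv)] For all $\beta>0$, the trace norm of $\rho_\beta(H')-\mathcal U\rho_\beta(H)\mathcal U^*$ is at most $\beta\varepsilon+2n_ae^{-\beta\Delta}$.
\end{enumerate}
\end{corollary}

For example, a lattice Hamiltonian with inverse polynomial gap $\gamma\le1$ has a $2$-local simulator which, after its strength is normalized to $1$, still has gap $\gamma/(\log n)^{O(1)}$. At any fixed temperature, part (iv) needs only $\Delta=O(\log(n/\varepsilon))$.

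\section{Proofs}\label{sec:proofs}

We construct cells in Section~\ref{sec:cells}. In Section~\ref{sec:norm} we introduce two measures of size for operators on cells, which control the sum and the weight of their Pauli strings. In Section~\ref{sec:projection} we compute the projection of an arbitrary family of cells. We then choose the cells to satisfy the order conditions, which proves Theorem~\ref{thm:poly} in Section~\ref{sec:order}. The remaining statements are deduced in Section~\ref{sec:rest}.

Fix $p$, and put $q=\lceil2kp\log_2(4b)\rceil$. Implied constants in this section depend only on $k$ until Section~\ref{sec:rest}.

\subsection{Cells}\label{sec:cells}

A \emph{table} consists of distinct Pauli strings $P_\omega$, $\omega\in\Omega$, on a set of at most $b$ system qubits, together with signs $s_\omega=\pm1$ and positive numbers $\pi_\omega$ that sum to $1$. We require $|\Omega|\le2^q$. For a cell $c$, we write $N_c$ for the number of its excited ancillas and $\ket0$ for its vacuum.

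\begin{lemma}\label{lem:cell}
There is an integer $T=O(bq)$ such that, with $\kappa=2(q+2)T^2$, the following holds. For every table there are $2$-local Hamiltonians $H_c$ and $V_c$, on its system qubits and $O(b2^q)$ ancillas, with these properties.
\begin{enumerate}
\item[(i)] $H_c\ge N_c$, $\str(H_c)=O(\kappa b)$, and $|V_c|_1\le2|\Omega|^{1/2}$.
\item[(ii)] The ancillas have a subspace $\cC_c$ with an orthonormal basis consisting of $\ket0$ and the vertices of disjoint trees $\cT_\omega$, $\omega\in\Omega$. Each tree has at most $T$ vertices, degree at most $3$, and two marked vertices $\mathrm{in}_\omega$ and $\mathrm{out}_\omega$. Each vertex is an eigenvector of $N_c$ with eigenvalue in $[1,q+2]$.
\item[(iii)] Each edge $\{\alpha,\alpha'\}$ has a label $L_{\alpha\alpha'}$. The labels other than $I$ in $\cT_\omega$ are the nontrivial single-qubit factors of $P_\omega$. Each occurs once, on the path from $\mathrm{in}_\omega$ to $\mathrm{out}_\omega$.
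\item[(iv)] The tensor product of the system with $\cC_c$ is invariant under $H_c$ and $V_c$, and there
\begin{align}
H_c&=N_c+\kappa\sum_{\{\alpha,\alpha'\}}\Bigl(\ket\alpha\bra\alpha+\ket{\alpha'}\bra{\alpha'}-L_{\alpha\alpha'}\otimes\bigl(\ket\alpha\bra{\alpha'}+\ket{\alpha'}\bra\alpha\bigr)\Bigr),\label{eq:Hc}\\
V_c&=\sum_\omega\sqrt{\pi_\omega}\,\bigl(\ket{\mathrm{in}_\omega}-s_\omega\ket{\mathrm{out}_\omega}\bigr)\bra0+\mathrm{h.c.}\label{eq:Vc}
\end{align}
\end{enumerate}
The operator $H_c$ and the trees do not depend on the numbers $\pi_\omega$ and $s_\omega$.
\end{lemma}

\begin{proof}
The cell contains a single excitation, the walker, which moves along a track. It leaves a trail in a binary tree so that it can find its way back from couplings that are shared by all $\omega$.

\emph{The track.} Identify $\Omega$ with a set of leaves of the complete binary tree of depth $q$. For each node $u$ other than the root, introduce a \emph{trail qubit}, with number operator $n_u$ and flip operator $X_u$. A \emph{test tree} is a copy of the binary tree in which the edge from $u$ to its parent is labelled $n_u$. A \emph{flip tree} is a copy in which that edge is replaced by two edges in series, the one nearer $u$ labelled $X_u$ and the one nearer the parent labelled $n_u$.

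Let $v_1,\dots,v_\ell$ be the system qubits of the table, and let $P_{\omega,i}$ be the factor of $P_\omega$ at $v_i$. Set $P_{\omega,0}=P_{\omega,\ell+1}=I$. For each $i\in\{1,\dots,\ell\}$ and $\sigma\in\{I,X,Y,Z\}$, take two test trees, called the up-tree and the down-tree of $(i,\sigma)$. Join their roots by an edge labelled by $\sigma$ acting on $v_i$. Do the same for $(0,I)$ and $(\ell+1,I)$, except that the up-tree of $(0,I)$ and the down-tree of $(\ell+1,I)$ are flip trees. For $\omega\in\Omega$ and $0\le i\le\ell$, join leaf $\omega$ of the down-tree of $(i,P_{\omega,i})$ to leaf $\omega$ of the up-tree of $(i+1,P_{\omega,i+1})$ by an edge labelled $I$. The resulting graph is the track. Let $y_\omega$ and $z_\omega$ be leaf $\omega$ of the first and the last flip tree, respectively.

\emph{The Hamiltonians.} Introduce a \emph{flag qubit} $f$, one qubit for each vertex of the track, and two qubits $e_+,e_-$ for each edge $e$. Write $\sigma^-=\ket0\bra1$ and $\sigma^+=\ket1\bra0$. For an edge $e=(y,y')$ with label $L$, put
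\[
B_e=\sigma_y^--\frac{\sigma^-_{e_+}+\sigma^-_{e_-}}{\sqrt2},\qquad
B_e'=\sigma_{y'}^--\frac{\sigma^-_{e_+}-\sigma^-_{e_-}}{\sqrt2},
\]
\[
h_e=B_e^*B_e+B_e'^*B_e'+(L^2-L)n_{e_+}+(L^2+L)n_{e_-}.
\]
The label $L$ is the identity, a Pauli matrix or a projector, and it acts on one qubit. Hence $h_e$ is $2$-local and $h_e\ge0$. Define
\[
H_c=N_c+\kappa\sum_eh_e,\qquad
V_c=\sum_\omega\sqrt{\pi_\omega}\,\sigma_f^+\bigl(\sigma^+_{y_\omega}-s_\omega\sigma^+_{z_\omega}\bigr)+\mathrm{h.c.}
\]
Each trail qubit occurs in $O(\ell)$ of the terms $h_e$, and every other qubit occurs in $O(1)$ of them. Also $|V_c|_1=2\sum_\omega\sqrt{\pi_\omega}$. This proves (i).

\emph{The invariant subspace.} The operator $H_c$ conserves the flag and the number of excited track qubits. Consider states in which the flag and exactly one track qubit are excited. For the position of this walker, use the orthonormal basis consisting of the vertices $\ket y$ and the vectors
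\[
\ket{e'}=\frac{\ket{e_+}+\ket{e_-}}{\sqrt2},\qquad\ket{e''}=\frac{\ket{e_+}-\ket{e_-}}{\sqrt2}.
\]
In this basis, $B_e^*B_e$ is the graph Laplacian of an edge $\{y,e'\}$, and $B_e'^*B_e'$ is that of an edge $\{e'',y'\}$. The rest of $h_e$ acts on the span of $\ket{e'}$ and $\ket{e''}$ as
\[
\begin{pmatrix}L^2&-L\\-L&L^2\end{pmatrix}.
\]
So $H_c$ has the form~\eqref{eq:Hc} on a graph whose vertices are pairs consisting of a position and a set of excited trail qubits. Crossing from $e'$ to $e''$ flips the trail qubit $u$ if $L=X_u$. If $L=n_u$, the crossing is present exactly when $u$ is excited. If $L$ acts on the system, it becomes the label of the crossing.

Let $\mathrm{in}_\omega$ and $\mathrm{out}_\omega$ be the pairs $(y_\omega,\emptyset)$ and $(z_\omega,\emptyset)$, and let $\cT_\omega$ be the connected component of $\mathrm{in}_\omega$. Starting from $\mathrm{in}_\omega$, the walker climbs the first flip tree and excites the trail qubits between $\omega$ and the root. In every test tree it can then move only between the root and leaf $\omega$. It therefore crosses the edges labelled $P_{\omega,1},\dots,P_{\omega,\ell}$ in turn. Finally it descends the last flip tree, erases the trail, and reaches $\mathrm{out}_\omega$. Any attempt to turn towards a sibling of a node on the trail meets a failed test and ends after one step.

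Thus $\cT_\omega$ is a path with pendant edges, it has $O(bq)$ vertices, and the components for different $\omega$ are disjoint. Each vertex has one flag, one walker and at most $q$ trail qubits excited. This proves (ii), (iii) and~\eqref{eq:Hc}. On the vertices of the trees, the creation part of $V_c$ vanishes because the flag is set. The annihilation part vanishes except at $\mathrm{in}_\omega$ and $\mathrm{out}_\omega$, where the trail is empty. This proves~\eqref{eq:Vc}.
\end{proof}

We call a cell \emph{clean} if its state lies in $\cC_c$. Until the last step of Section~\ref{sec:order}, all cells are restricted to their clean subspaces. Let $\Pi_c=\ket0\bra0$ and $Q_c=I-\Pi_c$. For a set $\mathsf X$ of cells, put
\[
\Pi_{\mathsf X}=\prod_{c\in\mathsf X}\Pi_c,\qquad H_{\mathsf X}=\sum_{c\in\mathsf X}H_c .
\]
Then $H_{\mathsf X}\Pi_{\mathsf X}=0$ and $H_{\mathsf X}\ge I-\Pi_{\mathsf X}$. Let $R_{\mathsf X}$ be the inverse of $H_{\mathsf X}$ on the range of $I-\Pi_{\mathsf X}$, extended by zero.

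It is convenient to attach a Pauli string to each basis vector. On the path from $\mathrm{in}_\omega$ to $\mathrm{out}_\omega$, choose a base vertex that divides the nontrivial labels as evenly as possible. For $\alpha\in\cT_\omega$, let $J_\alpha$ be the product of the labels between the base vertex and $\alpha$. Let $J_0=I$.

The next lemma shows that a cell generates its table at second order, with only a polynomial loss.

\begin{lemma}\label{lem:signal}
Let $g=1/((q+2)T)$. There are numbers $g_\omega\ge g$, independent of $\pi$ and $s$, such that
\[
-\bra0V_cR_{\{c\}}V_c\ket0=\sum_\omega g_\omega\pi_\omega s_\omega P_\omega+(\text{a scalar}).
\]
\end{lemma}

\begin{proof}
The labels in $\cT_\omega$ commute, and $J_\alpha J_{\alpha'}=L_{\alpha\alpha'}$ on each edge. Conjugation by $\sum_\alpha J_\alpha\otimes\ket\alpha\bra\alpha$ therefore turns the block of $H_c$ on $\cT_\omega$ into the scalar matrix $N_c+\kappa\mathcal L$, where $\mathcal L$ is the Laplacian of $\cT_\omega$. Let $\phi=(N_c+\kappa\mathcal L)^{-1}\ket{\mathrm{in}_\omega}$. Since $J_{\mathrm{in}_\omega}J_{\mathrm{out}_\omega}=P_\omega$, the formula holds with $g_\omega=2\phi(\mathrm{out}_\omega)$.

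The matrix $N_c+\kappa\mathcal L$ is strictly diagonally dominant with nonpositive off-diagonal entries, so $\phi\ge0$. Summing its equations over all vertices gives $\sum_\alpha N_c(\alpha)\phi(\alpha)=1$, and hence $\max\phi\ge g$. Summing them over the side of an edge $\{\alpha,\alpha'\}$ that does not contain $\mathrm{in}_\omega$ gives $\kappa|\phi(\alpha)-\phi(\alpha')|\le1$. Thus $\phi(\mathrm{out}_\omega)\ge g-T/\kappa=g/2$.
\end{proof}

\subsection{A Norm and a Width}\label{sec:norm}

From now on we consider a \emph{family} of cells, with at most one cell $c=(v,m)$ for each system qubit $v$ and each $m\in\{1,\dots,p\}$. We call $m=m_c$ the \emph{level} of the cell and place its ancillas at $v$. Its strings must be supported in $\cB(v,m)$ and have weight at most $2km$. Consequently
\begin{equation}\label{eq:tablesize}
|\Omega|\le(4b)^{2km}\le2^q .
\end{equation}
Two cells are \emph{adjacent} if their balls meet, so every cell is adjacent to itself. Any ball of radius at most $p$ meets the balls of at most $a=pb^2$ cells.

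A \emph{configuration} $\alpha$ is a choice of basis vector $\alpha_c$ in each cell. Give the vacuum of a cell the weight $1$ and each vertex of $\cT_\omega$ the weight $\sqrt{\pi_\omega}$. Let $\psi(\alpha)$ be the product of these weights over the cells, and let $J_\alpha=\prod_cJ_{\alpha_c}$. Write an operator as $W=\sum W_{\alpha\alpha'}\otimes\ket\alpha\bra{\alpha'}$, where the entries $W_{\alpha\alpha'}$ act on the system. Define
\[
\tn W=\max_{F\in\{W,W^*\}}\ \max_\alpha\ \sum_{\alpha'}|F_{\alpha\alpha'}|_1\,\frac{\psi(\alpha')}{\psi(\alpha)} .
\]
This norm is submultiplicative, because $|\cdot|_1$ is. It dominates $\|\cdot\|$ by the Schur test. It does not change when $W$ is tensored with the identity on further cells.

We say that $W$ has \emph{width} at most $w$ if every Pauli string occurring in any entry $W_{\alpha\alpha'}$ is, up to a phase, the product of $J_\alpha J_{\alpha'}$ and a string of weight at most $w$. Up to phases, Pauli strings commute and square to $I$. Hence width is subadditive under products, and it does not increase under sums or adjoints.

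\begin{lemma}\label{lem:sizes}
Let $h=q+2+6\kappa$. Then
\[
\tn{H_c}\le h,\qquad\tn{V_c}\le2,\qquad\tn{\Pi_{\mathsf X}}\le1,\qquad\tn{R_{\mathsf X}}\le1 .
\]
The operators $H_c$, $\Pi_{\mathsf X}$ and $R_{\mathsf X}$ have width $0$, and $V_c$ has width at most $km_c$.
\end{lemma}

\begin{proof}
The claims about $H_c$ and $\Pi_{\mathsf X}$ are immediate from~\eqref{eq:Hc}. For $V_c$, the weighted sum of the vacuum row is $2\sum_\omega\pi_\omega=2$, and that of any other row is at most $1$. The entries of $V_c$ are scalars, and $J_{\mathrm{in}_\omega}$ and $J_{\mathrm{out}_\omega}$ have weight at most $km_c$ by the choice of base vertex. This bounds its width.

On the range of $I-\Pi_{\mathsf X}$, write $H_{\mathsf X}=\mathsf D-\mathsf O$, where $\mathsf D$ is the scalar diagonal part. The operator $\mathsf O$ has width $0$ and joins only configurations of equal weight. Let $|\mathsf O|$ be the scalar matrix with entries $|\mathsf O_{\alpha\alpha'}|_1$. By~\eqref{eq:Hc}, every row sum of $\mathsf D-|\mathsf O|$ equals a number of excited ancillas, so it is at least $1$. The series
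\[
R_{\mathsf X}=\sum_{j\ge0}(\mathsf D^{-1}\mathsf O)^j\mathsf D^{-1}
\]
therefore converges. It is majorized entrywise by $(\mathsf D-|\mathsf O|)^{-1}$, a nonnegative matrix with row sums at most $1$. Each of its terms has width $0$.
\end{proof}

\subsection{The Projection}\label{sec:projection}

We now attach a real coupling $x_c$ to each cell and study $\sum_c(H_c+x_cV_c)$. For a multi-index $\nu=(\nu_c)$, write
\[
x^\nu=\prod_cx_c^{\nu_c},\qquad|\nu|=\sum_c\nu_c,\qquad\ord\nu=\sum_cm_c\nu_c .
\]
Call $\nu$ \emph{connected} if its support is connected under adjacency, and \emph{even} if every $\nu_c$ is even.

We construct a generator $S=\sum_{1\le|\nu|\le2p}x^\nu S_\nu$ by induction on $|\nu|$, using the expansion
\begin{equation}\label{eq:lie}
e^{-S}Fe^S=\sum_{j\ge0}\frac1{j!}\,[\cdots[[F,\underbrace{S],S],\dots,S}_{j}].
\end{equation}
Let $\mathsf X=\supp\nu$. Collect the coefficient of $x^\nu$ in~\eqref{eq:lie} for $F=\sum_{c\in\mathsf X}(H_c+x_cV_c)$, omit the term $[H_{\mathsf X},S_\nu]$, and call the result $W_\nu$. It is Hermitian and involves only generators of lower degree. Define
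\begin{equation}\label{eq:gen}
F_\nu=R_{\mathsf X}W_\nu\Pi_{\mathsf X},\qquad S_\nu=F_\nu^*-F_\nu,\qquad M_\nu=\iota^*W_\nu\iota .
\end{equation}
With respect to $\Pi_{\mathsf X}$, the operator $S_\nu$ has the off-diagonal block form that generates geodesics on the Grassmannian. Since $H_{\mathsf X}\Pi_{\mathsf X}=0$, it removes exactly the part of $W_\nu$ that leads out of the vacuum:
\begin{equation}\label{eq:cancel}
W_\nu+[H_{\mathsf X},S_\nu]=M_\nu\otimes I+(I-\Pi_{\mathsf X})(W_\nu-M_\nu\otimes I)(I-\Pi_{\mathsf X}).
\end{equation}
The operators $W_\nu$, $S_\nu$ and $M_\nu$ depend only on the cells in $\mathsf X$, and they act only on those cells and their balls.

\begin{lemma}\label{lem:structure}
\begin{enumerate}
\item[(i)] $W_\nu=0$ unless $\nu$ is connected.
\item[(ii)] $M_\nu=0$ unless $\nu$ is even.
\item[(iii)] $W_\nu$ and $S_\nu$ have width at most $k\ord\nu$. In particular, every string in $M_\nu$ has weight at most $k\ord\nu$.
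\item[(iv)] If $\nu=2e_c$, meaning that $\nu_c=2$ and all other entries vanish, then $M_\nu=-\bra0V_cR_{\{c\}}V_c\ket0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nested commutator vanishes unless each new factor is adjacent to an earlier one, so (i) follows by induction.

Conjugation by $I-2Q_c$ changes the sign of $V_c$. It fixes every other $V_{c'}$ and every $H_{c'}$, $\Pi_{\mathsf X}$ and $R_{\mathsf X}$. It therefore multiplies $W_\nu$ by $(-1)^{\nu_c}$. Since $(I-2Q_c)\iota=\iota$, this gives (ii).

The operators $W_\nu$ and $S_\nu$ are sums of products that contain $V_c$ exactly $\nu_c$ times and otherwise only factors of width $0$. This gives (iii).

For (iv), note that $W_{e_c}=V_c$ and $[H_c,S_{e_c}]=-V_c$. Hence $W_{2e_c}=\frac12[V_c,S_{e_c}]$, whose vacuum entry is the stated operator.
\end{proof}

The next lemma gives bounds that are uniform in the number of qubits and in the tables.

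\begin{lemma}\label{lem:normal}
There is a number $2\le\Lambda\le(bp)^C$ such that the following holds for every family of cells. For each cell $c$ and each $s\le2p$,
\begin{equation}\label{eq:local}
\sum_{|\nu|=s,\ \nu_c>0}\tn{S_\nu}\le\Lambda^s,\qquad
\sum_{|\nu|=s,\ \nu_c>0}|M_\nu|_1\le\Lambda^s .
\end{equation}
If $|x_c|\le t\le1/(16\Lambda)$ for all $c$, then
\begin{equation}\label{eq:normal}
e^{-S}\sum_c(H_c+x_cV_c)\,e^S=M\otimes I+A_0+E_0,\qquad M=\sum_{1\le|\nu|\le2p}x^\nu M_\nu,
\end{equation}
where $A_0$ and $E_0$ are Hermitian, $A_0\iota=0$, $A_0\ge\frac12\sum_cN_c$, and $\|E_0\|\le4hnp(\Lambda t)^{2p+1}$.
\end{lemma}

\begin{proof}
By an \emph{interaction of size $s$} we mean a list of operators, each assigned a nonempty set of at most $s$ cells and acting only on those cells and their balls. Its \emph{local norm} is the maximum over $c$ of the sum of $\tn\cdot$ over the operators whose set contains $c$. The commutator of two interactions is the list of commutators of pairs with adjacent sets, each assigned the union of the two sets.

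Suppose the two interactions have sizes $s$ and $s'$. A union contains $c$ only if one of its two sets does, and a set of $s$ cells is adjacent to at most $as$ cells. So the local norm of the commutator is at most $2a(s+s')$ times the product of the local norms. All sizes below satisfy $s+s'\le(2p+1)^2$. We may therefore use the constant
\[
\mu=2a(2p+1)^2 .
\]

\emph{The coefficients.} Let $\sigma_s$ be the local norm of $(S_\nu)_{|\nu|=s}$. Apply~\eqref{eq:lie} to every $H_c$ and every $x_cV_c$, and list the coefficients of total degree $s$ in $x$, omitting the single commutators $[H_c,S_\nu]$. Let $\tau_s$ be the local norm of this list. Each $W_\nu$ with $|\nu|=s$ is a sum of entries of the list whose set is $\supp\nu$. By~\eqref{eq:gen} and Lemma~\ref{lem:sizes}, we have $\sigma_s\le2\tau_s$, and the second sum in~\eqref{eq:local} is at most $\tau_s$.

Put $\eta=2\mu h$, $\Lambda=(4\eta)^2$, and $u_s=\sum_{r\le s}\mu\sigma_r\Lambda^{-r}$, with $u_0=0$. An entry of the list either starts with $H_c$ and has at least two generators, or starts with $V_c$ and has any number of generators. In a term of degree at most $s$, these generators all have degree below $s$. As long as $u_{s-1}<1$, it follows that
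\[
u_s\le2\mu\sum_{r\le s}\tau_r\Lambda^{-r}\le\eta\,\frac{u_{s-1}^2+\Lambda^{-1}}{1-u_{s-1}} .
\]
If $u_{s-1}\le1/(4\eta)$, then the right-hand side is at most $1/(4\eta)$. By induction, the middle expression is at most $1/(4\eta)$ for all $s\le2p$. Hence $\sigma_s$, $\tau_s$ and $h\mu\sigma_s$ are all at most $\Lambda^s$. The last of these bounds the local norm of the omitted commutators. This proves~\eqref{eq:local}.

\emph{The remainder.} Let $E_0$ be the left-hand side of~\eqref{eq:normal} minus its Taylor polynomial of degree $2p$ in $x$. Since $S$ is skew-Hermitian, truncating~\eqref{eq:lie} after $j=2p$ leaves an error no larger in norm than the term with $j=2p+1$. So $\|E_0\|$ is bounded by the sum of the norms of the nested commutators that have at most $2p+1$ generators and total degree $s\ge2p+1$. For these we have $t^s\le(\Lambda t)^{2p+1}\Lambda^{-s}$, so their local norm is at most
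\[
(\Lambda t)^{2p+1}\,h\,\frac{1+\Lambda^{-1}}{1-u_{2p}}\le4h(\Lambda t)^{2p+1}.
\]
There are at most $np$ cells, which gives the bound on $E_0$.

\emph{The Taylor polynomial.} Its constant term is $\sum_cH_c$. Its coefficient at $x^\nu$ is the operator~\eqref{eq:cancel}, plus the coefficients $G_{\nu,c}$ of $x^\nu$ in $e^{-S}H_ce^S$ for the cells $c\notin\mathsf X=\supp\nu$. The generators that occur in $G_{\nu,c}$ act trivially on the ancillas of $c$, and $H_c=Q_cH_cQ_c$. Hence $G_{\nu,c}=Q_cG_{\nu,c}Q_c$.

Let $A_0$ be the Taylor polynomial minus $M\otimes I$. All of its terms annihilate the range of $\iota$. The last term of~\eqref{eq:cancel} has norm at most $2\|W_\nu\|$, so it is bounded below by $-2\|W_\nu\|\sum_{c\in\mathsf X}Q_c$. Likewise $G_{\nu,c}\ge-\|G_{\nu,c}\|Q_c$. For fixed $c$ and degree $s$, the coefficients of $Q_c$ in these bounds add up to at most $2\tau_s+(\tau_s+h\mu\sigma_s)\le4\Lambda^s$ in absolute value. Therefore
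\[
A_0\ge\sum_c\Bigl(H_c-4\sum_{s\ge1}(\Lambda t)^sQ_c\Bigr)\ge\sum_c(H_c-8\Lambda t\,Q_c)\ge\frac12\sum_cN_c,
\]
where we used $H_c\ge N_c\ge Q_c$.
\end{proof}

\subsection{The Order Conditions}\label{sec:order}

We now prove Theorem~\ref{thm:poly}. We take $x_c=\xi_ct^{m_c}$ with constants $\xi_c>0$ to be chosen, so that
\[
\cH(t)=\sum_c\bigl(H_c+\xi_ct^{m_c}V_c\bigr)
\]
has degree at most $p$, and $x^\nu=\xi^\nu t^{\ord\nu}$. By Lemma~\ref{lem:structure}(ii), $M$ contains only even powers of $t$. Up to order $2p$ there are thus just $p$ conditions: modulo scalars, the coefficient of $t^2$ must be $gH$, and those of $t^4,\dots,t^{2p}$ must vanish.

We will need a simple fact about balls. If $\cB(u,m)$ meets $\cB(v,m')$, then a shortest path from $u$ to $v$ contains a vertex within distance $m'$ of $u$ and within distance $m$ of $v$. The ball of radius $m+m'$ about that vertex contains both balls. By induction, the balls of a connected set $\mathsf X$ of cells lie in a single ball of radius $\sum_{c\in\mathsf X}m_c$.

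\begin{lemma}\label{lem:order}
Let $\Gamma=\Lambda^2(2a/g)^{1/2}$. There is a family of cells, with $\xi_c\le\Gamma^{m_c-1}$ for all $c$, such that
\begin{equation}\label{eq:order}
\sum_{1\le\ord\nu\le2p}x^\nu M_\nu=\theta(t)I+gt^2H
\end{equation}
for some real polynomial $\theta$.
\end{lemma}

\begin{proof}
Let $Z=\sum_\omega z_\omega P_\omega$ be traceless and Hermitian, with all $z_\omega\ne0$. Suppose that its strings are supported in $\cB(v,m)$ and have weight at most $2km$. Build the cell $c=(v,m)$ from these strings, with
\[
\xi_c^2=\sum_\omega\frac{|z_\omega|}{g_\omega},\qquad\pi_\omega=\frac{|z_\omega|}{g_\omega\xi_c^2},\qquad s_\omega=\operatorname{sign}z_\omega .
\]
If $Z=0$, omit the cell. By Lemmas~\ref{lem:signal} and~\ref{lem:structure}(iv), the multi-index $2e_c$ contributes $t^{2m}Z$ plus a scalar to $M$. Moreover
\begin{equation}\label{eq:xi}
\xi_c^2\le|Z|_1/g .
\end{equation}
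We choose the operators $Z=Z_{v,m}$ by induction on $m$.

For $m=1$, assign each string of $H$ to one of the qubits on which it acts. Let $Z_{v,1}$ be $g$ times the part of $H$ assigned to $v$. It is supported in $\cB(v,1)$, and $|Z_{v,1}|_1\le g$. Hence $\xi_c\le1$. The only even multi-indices of order $2$ are the $2e_c$ with $m_c=1$, so the first condition holds.

Let $2\le m\le p$. Apart from the multi-indices $2e_c$ with $m_c=m$, the coefficient of $t^{2m}$ receives contributions from the even connected $\nu$ with $\ord\nu=2m$ and $|\nu|\ge4$. Such a $\nu$ involves only cells of level below $m$, which have already been chosen. Since $\nu$ is even, $\sum_{c\in\supp\nu}m_c\le m$. So the balls of its cells lie in some ball $\cB(v(\nu),m)$. Let $Z_{v,m}$ be the traceless part of
\[
-\sum_{\nu:\ v(\nu)=v}\xi^\nu M_\nu .
\]
By Lemma~\ref{lem:structure}(iii), its strings have weight at most $2km$. With this choice the coefficient of $t^{2m}$ in $M$ is a scalar.

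It remains to bound $\xi_c$. The induction hypothesis gives $\xi^\nu\le\Gamma^{2m-|\nu|}$. Each $\nu$ with $v(\nu)=v$ involves one of the at most $a$ cells whose balls meet $\cB(v,m)$. By~\eqref{eq:local} and $\Gamma\ge2\Lambda$,
\[
|Z_{v,m}|_1\le a\sum_{s\ge4}\Lambda^s\Gamma^{2m-s}\le2a\Lambda^4\Gamma^{2m-4}=g\,\Gamma^{2m-2}.
\]
Now~\eqref{eq:xi} gives $\xi_c\le\Gamma^{m-1}$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:poly}}
Take the family from Lemma~\ref{lem:order}. It has $O(npb2^q)\le n(bp)^{Cp}$ ancillas. Choose $K\le(bp)^C$ larger than each of
\[
16(4b)^k\Gamma,\qquad5hp,\qquad1/g,\qquad4a\Lambda,\qquad1+\str\Bigl(\sum_cH_c\Bigr).
\]
This is possible because each system qubit belongs to at most $a$ cells. Let $0<t\le1/K$. Then $x_c\le t\le1/(16\Lambda)$. By Lemma~\ref{lem:cell}(i) and~\eqref{eq:tablesize},
\begin{equation}\label{eq:weak}
|x_cV_c|_1\le2\bigl((4b)^k\Gamma t\bigr)^{m_c}\le\tfrac18 .
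\end{equation}
The operators $V_c$ act on disjoint sets of ancillas, so $\str(\cH(t))\le K$.

The terms of $M$ that are absent from~\eqref{eq:order} have $\ord\nu>2p$, and for them $x^\nu\le(\Gamma t)^{2p+1}\Gamma^{-|\nu|}$. Hence~\eqref{eq:local} gives
\begin{equation}\label{eq:M}
\|M-\theta(t)I-gt^2H\|\le np(\Gamma t)^{2p+1}\sum_{s\ge1}(\Lambda/\Gamma)^s\le np(\Gamma t)^{2p+1}.
\end{equation}

We must now account for states in which some cells are not clean. Extend $S_\nu$ by zero to the states in which some cell of $\supp\nu$ lies in $\cC_c^\perp$, and put $U=e^S$. The full space is the orthogonal sum of sectors, indexed by the set $\cD$ of cells that lie in $\cC_c^\perp$. Each sector is invariant under $\cH(t)$, $U$ and every $N_c$.

On the sector $\cD$, the operator $S$ is the generator that Section~\ref{sec:projection} assigns to the family of cells outside $\cD$. Let $M^{\cD}$, $A_0^{\cD}$ and $E_0^{\cD}$ be the operators that Lemma~\ref{lem:normal} gives for this family. On this sector,
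\[
U^*\cH(t)U=M\otimes I+A+E_0^{\cD},
\]
where
\[
A=A_0^{\cD}+(M^{\cD}-M)\otimes I+\sum_{c\in\cD}U^*(H_c+x_cV_c)U .
\]
For $c\in\cD$, the unitary $U$ commutes with $N_c$, so~\eqref{eq:weak} gives $U^*(H_c+x_cV_c)U\ge N_c-\frac18$. Also $N_c\ge1$, because the vacuum is clean. By~\eqref{eq:local}, $\|M^{\cD}-M\|\le2\Lambda t|\cD|\le|\cD|/8$. Therefore $A\ge\frac12N$ on every sector.

The range of $\iota$ lies in the sector $\cD=\emptyset$, where $A=A_0$. Thus $A\iota=0$. Combining~\eqref{eq:M} with the bound on $E_0^{\cD}$ yields~\eqref{eq:poly} with
\[
\|E\|\le(4h+1)np(Kt)^{2p+1}\le nK(Kt)^{2p+1}.
\]

Finally, let $O$ act on $w$ system qubits. It commutes with $S_\nu$ unless $\nu$ involves one of the at most $wa$ cells whose balls contain one of these qubits. By~\eqref{eq:local},
\[
\|U^*OU-O\|\le\|[S,O]\|\le2wa\|O\|\sum_{s\ge1}(\Lambda t)^s\le wKt\|O\| .
\]
Each nonzero $S_\nu$ involves a connected set of at most $2p$ cells, so it is supported in a ball of radius $2p^2$. \qed

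\subsection{Simulation and Its Consequences}\label{sec:rest}

\paragraph{Proof of Theorem~\ref{thm:sim}}
Choose $t$ so that
\[
Kt=\min\bigl\{K^{-4}(\varepsilon/n)^{1/p},\ \Delta^{-1/2}\bigr\},
\]
and put $H'=(\cH(t)-\theta(t)I)/(gt^2)$. Divide~\eqref{eq:poly} by $gt^2$. The error becomes at most
\[
nK^4(Kt)^{2p-1}\le nK^4(Kt)^p\le\varepsilon .
\]
The operator $A$ becomes at least $N/(2t^2)\ge\Delta N$. The bound on $U^*OU-O$ holds because $Kt\le\Delta^{-1/2}$. The strength of $H'$ is at most
\[
K^2/t^2\le K^{12}\max\bigl\{\Delta,(n/\varepsilon)^{2/p}\bigr\}.
\]
The operation count is established in Section~\ref{sec:computing}. \qed

\paragraph{Proof of Corollary~\ref{cor:main}}
Let $\delta'\in(0,1)$ be a small constant. In case (i), take $p=\lceil\delta'L/\log L\rceil$. Then $bp\le L^{O(1)}$ and $(n/\varepsilon)^{2/p}\le L^{2/\delta'}$, while $(bp)^{Cp}\le e^{O(\delta'L+\log L)}$. In case (ii), take $p=\lceil\delta'\sqrt L\rceil$. Then $bp\le e^{O(p)}$ and $(n/\varepsilon)^{2/p}\le e^{2\sqrt L/\delta'}$, while $(bp)^{Cp}\le e^{O(\delta'^2L+1)}$. The implied constants do not depend on $\delta'$. In both cases the number of ancillas is $O(ne^{\delta L})$ once $\delta'$ is small enough. \qed

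\paragraph{Proof of Corollary~\ref{cor:physics}}
Let $\widetilde H=H\otimes I+A$. The range of $\iota$ is invariant under $\widetilde H$, which acts there as $H$. On the orthogonal complement, $\widetilde H\ge E_1(H)+\Delta$. Part (i) now follows from Weyl's inequality.

For (ii), the same argument gives $E_{r+1}(H')\ge E_1(H)+\gamma-\varepsilon$. Let $\Psi=\mathcal U\Phi$. Then $\|(H'-E_1(H))\Psi\|\le\varepsilon$, and so
\[
\|(I-\Pi')\Psi\|\le\frac{\varepsilon}{\gamma-\varepsilon}\le\frac{2\varepsilon}\gamma\le\frac12 .
\]
The singular values of $\Pi'\Psi$ thus lie in $[1-2\varepsilon/\gamma,1]$. Passing to the polar factor changes $\Pi'\Psi$ by at most $2\varepsilon/\gamma$, and the triangle inequality gives (ii).

Part (iii) follows from $\|H'\mathcal U-\mathcal UH\|\le\varepsilon$ and Duhamel's formula.

For (iv), the inequality $\widetilde H\ge H\otimes I+\Delta N$ gives
\[
\tr e^{-\beta\widetilde H}\le(1+e^{-\beta\Delta})^{n_a}\tr e^{-\beta H}.
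\]
Hence $\rho_\beta(\widetilde H)$ has weight at most $n_ae^{-\beta\Delta}$ outside the range of $\iota$. It is block diagonal, so its distance from $\iota\rho_\beta(H)\iota^*$ in trace norm is at most $2n_ae^{-\beta\Delta}$. Now let $\rho=\rho_\beta(\widetilde H)$ and $\rho'=\rho_\beta(\widetilde H+E)$. The two relative entropies between these states add up to $\beta\tr((\rho-\rho')E)$. By Pinsker's inequality this sum is at least $\|\rho-\rho'\|_{\mathrm{tr}}^2$. Therefore $\|\rho-\rho'\|_{\mathrm{tr}}\le\beta\varepsilon$. \qed

\section{Computing the Couplings}\label{sec:computing}

The proof of Lemma~\ref{lem:order} is an algorithm. For $m=1,\dots,p$, one evaluates $M_\nu$ by the recursion~\eqref{eq:gen} for the even connected $\nu$ of order $2m$, and one reads off the tables of level $m$. We count arithmetic operations, comparisons and square roots of real numbers.

A connected multi-index with $|\nu|\le2p$ can be listed cell by cell so that each cell is adjacent to an earlier one. There are therefore at most $n(bp)^{Cp}$ of them. For each one, the recursion involves $p^{O(p)}$ nested commutators.

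Suppose that $\nu$ is even with $\ord\nu\le2p$. Then $\sum_{c\in\supp\nu}m_c\le p$. By~\eqref{eq:tablesize}, the cells in $\supp\nu$ have at most $(2T)^p(4b)^{2kp}$ clean configurations. All operators in the recursion have width at most $2kp$ and act on at most $b$ system qubits. Each matrix entry is thus a combination of at most $(4b)^{2kp}$ Pauli strings.

Since $H_{\mathsf X}$ has width $0$, conjugation by $\sum_\alpha J_\alpha\otimes\ket\alpha\bra\alpha$ turns it into a scalar matrix. So $R_{\mathsf X}$ and the numbers $g_\omega$ are found by ordinary matrix inversion. Altogether the algorithm takes $n(bp)^{Cp}$ operations, which completes the proof of Theorem~\ref{thm:sim}. In the two cases of Corollary~\ref{cor:main}, this is $O(n(n/\varepsilon)^\delta)$.

\section{Conclusion}

We have shown that the polynomial growth of interaction strength in locality reduction can be avoided for every Hamiltonian of bounded degree, and that polylogarithmic strength suffices on lattices. The simulator is a polynomial in the coupling constant whose coefficients are chosen for the accuracy of its projection.

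Several questions remain. We do not know whether constant strength is enough for~\eqref{eq:sim} with $\Delta=1$ and $\varepsilon$ polynomially small, or whether polylogarithmic strength is enough on expanders. The latter would seem to require different cells to share their couplings to the system. It would also be useful to replace the tables by short programs. This could reduce the number of ancillas per qubit to a polylogarithm and allow the simulator itself to be laid out on a lattice.

\end{document}
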